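\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Zl}{\overline{\mathbb{Z}}_\ell}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On congruences between arithmetic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal variety in any characteristic. We show that a semisimple arithmetic $\ell$-adic local system on $X$ which is trivial modulo $\ell^N$ is trivial as soon as $\ell^N$ exceeds a constant independent of $\ell$ and of the rank. This solves a problem left open by Kadets and Litt. The proof rests on a bound, uniform in $\ell$, for the small denominators of the Frobenius action on the fundamental group. We deduce that full level structures on abelian schemes over $X$ are bounded independently of the dimension. We also answer in the negative a question of Litt on uniformity in the curve, and we remove the Tate conjecture from his Frey--Mazur type theorem for large $\ell$.
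\end{abstract}

\maketitle

\section{Introduction}

An $\ell$-adic representation of the geometric fundamental group of a variety $X$ is called arithmetic if it is defined over a finitely generated field. The main examples are monodromy representations of families of varieties. Litt \cite{L1} discovered that they stay away from the trivial representation. In characteristic zero, there is a number $N(X,\ell)$ such that a semisimple arithmetic representation, of any rank, which is trivial modulo $\ell^{N(X,\ell)}$ is trivial. Uniformity in $\ell$ was studied by Cadoret and Moonen \cite{CM} and by Litt \cite{L2}, who showed that one can take $N(X,\ell)\to0$ as $\ell\to\infty$. These proofs use Galois elements which act on cohomology by homotheties.

Over a finite field such elements do not exist in general. Kadets and Litt \cite{KL} proved the existence of $N(X,\ell)$ for curves in positive characteristic by combining a non-commutative Siegel linearization theorem with Yu's bounds on linear forms in logarithms. These bounds deteriorate as $\ell$ grows, and it was left open in \cite[\S1.2]{KL} whether $N(X,\ell)$ tends to zero, or even stays bounded. We know of no later progress on this problem.

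Here we show that one can take
\begin{equation}\label{rate}
N(X,\ell)=\frac{\log C(X)}{\log\ell}
\end{equation}
for every normal variety $X$ and every prime $\ell$ different from the characteristic (Theorem \ref{varieties}). The central case is our main result, Theorem \ref{main}. For a curve of genus $g$ over $\F_q$ whose points at infinity are rational, it gives
\begin{equation}\label{poly}
C(X)=q^{c(g)},
\end{equation}
where the exponent is effective and depends only on $g$.

The method comes from the work of Alekseev, Podkopaeva and \v Severa \cite{APS} on denominators of Drinfeld associators. They solve, degree by degree, the equation expressing invariance under one Galois element. This element acts integrally in the variables $\gamma-1$, so the only denominators which occur are the numbers $\lambda^n-1$. A closely related estimate underlies \cite{L1}. We apply the same recursion to the trace of an arithmetic representation. The denominators are now the numbers $\lambda_1^{i_1}\cdots\lambda_r^{i_r}-1$, where the $\lambda_i$ are Frobenius eigenvalues. Counting them in the manner of Siegel \cite{Si} and Bruno \cite{Br} leads to an integral $B(\lambda)$. The new ingredient is the estimate $B(\lambda)=O(1/\log\ell)$ of Theorem \ref{bruno}. It holds because, for exponents bounded by a power of $\ell$, the denominators have only boundedly many different valuations. Yu's theorem is needed only for larger exponents, where its dependence on $\ell$ does no harm.

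The polynomial dependence on $q$ in \eqref{poly} is necessary. For every prime $\ell\geq5$ dividing $q-1$, we construct an irreducible arithmetic local system of rank two on a four-punctured line over $\F_q$ which is trivial modulo $q-1$ (Theorem \ref{example}). This gives a negative answer to Litt's question \cite[Question 4.3.5]{L1} on bounds depending only on $\ell$ and the gonality.

We give two applications. The first concerns abelian schemes over a fixed base $X$. Unless such a scheme is generically isogenous to a constant one, it has no full level $M$ structure for $M>M_0(X)$ prime to the characteristic (Theorem \ref{level}). The bound does not depend on the dimension. In positive characteristic, \cite{KL} bounds the exponent of each prime in $M$, but does not exclude any prime. The characteristic zero results of Nadel \cite{Na}, Hwang and To \cite{HT}, and Looper and Yap \cite{LY} are of a different kind: they are uniform in the base, but depend on the dimension.

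The second concerns congruences with a nontrivial, residually irreducible local system of geometric origin. In characteristic zero, Litt \cite{L2} bounded the depth $N$ of such congruences, and showed that the Tate conjecture implies $N\to0$ as $\ell\to\infty$. Theorem \ref{FM} gives the bound \eqref{rate} for large $\ell$ unconditionally, both in characteristic zero and over finite fields. It uses an estimate on periodic points which does not assume semisimplicity of Frobenius. This estimate is proved in the Appendix.

\section{The Frobenius action}

\subsection{Arithmetic representations}
Let $\ell$ be a prime different from the characteristic, and let $v$ be the valuation on $\Ql$ with $v(\ell)=1$. The valuation of a matrix or a vector is the least valuation of its entries. We write $\cO$ for the ring of integers of a finite extension of $\Q_\ell$. We enlarge it when needed, and no constant will depend on it.

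Representations $\rho:\pi_1(X)\to\GL_n(\Zl)$ are assumed continuous, so they take values in some $\GL_n(\cO)$. Semisimplicity and isomorphism are understood over $\Ql$. For a real number $N>0$, we say that $\rho$ is \emph{trivial modulo $\ell^N$} if $v(\rho(\gamma)-1)\geq N$ for all $\gamma$. In this case $\rho$ factors through the maximal pro-$\ell$ quotient of $\pi_1(X)$.

Let $X$ be a normal connected variety over an algebraically closed field $\Omega$. We call $\rho$ \emph{arithmetic} if it is isomorphic to the pull-back of a representation of $\pi_1(X_k)$, for some model $X_k$ of $X$ over a finitely generated subfield $k\subset\Omega$. The field $k$ may depend on $\rho$. When $\Omega$ is the algebraic closure of a finitely generated field, this agrees with the definition in \cite{KL}.

\subsection{Curves over $\F_q$}\label{curves}
Let $X$ be a smooth, geometrically connected affine curve of genus $g$ over $\F_q$ whose points at infinity are rational. Let $\Pi$ be the maximal pro-$\ell$ quotient of $\pi_1(X_{\overline\F_q})$. By \cite[XIII]{SGA1}, it is a free pro-$\ell$ group with generators $\gamma_1,\dots,\gamma_m$. The first $2g$ of them map to a basis of the Tate module $T_\ell J$ of the Jacobian of the compactification. The others generate inertia groups at all the points at infinity but one.

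A lift of the Frobenius automorphism of $\overline\F_q$ acts on $\Pi$ by an automorphism $F$, and
\begin{equation}\label{inertia}
F(\gamma_i)=b_i\,\gamma_i^q\,b_i^{-1}\qquad(i>2g)
\end{equation}
for some $b_i\in\Pi$. We call a representation $\rho$ of $\Pi$ \emph{periodic} if $\rho\circ F^M\cong\rho$ for some $M\geq1$. Arithmetic representations of $\Pi$ are periodic.

By Weil's theorems, Frobenius acts semisimply on $T_\ell J\otimes\Q_\ell$, and its eigenvalues are algebraic integers of absolute value $q^{1/2}$. Let $\lambda_1,\dots,\lambda_{r-1}$ be the distinct eigenvalues, and put $\lambda_r=q$. These numbers are $\ell$-adic units of logarithmic height at most $\log q$. They generate a field of degree at most $(2g)!$, and $r\leq 2g+1$. The product $\Delta=\prod_{i\neq j}(\lambda_i-\lambda_j)$ is a nonzero integer of absolute value at most $(2q)^{r^2}$. Hence
\begin{equation}\label{Delta}
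v(\Delta)\leq 2r^2\,\frac{\log q}{\log\ell}.
\end{equation}

The completed group algebra $\cO[[\Pi]]$ is the algebra $\cO\langle\!\langle x_1,\dots,x_m\rangle\!\rangle$ of non-commutative power series in $x_i=\gamma_i-1$.

\begin{proposition}\label{coordinates}
There are linear forms $z_1,\dots,z_m$ in the $x_i$, with coefficients in $\Delta^{-2}\cO$, and numbers $\mu_1,\dots,\mu_m\in\{\lambda_1,\dots,\lambda_r\}$ with the following properties. Each $x_i$ is an $\cO$-linear combination of $z_1,\dots,z_m$. If $z_i$ is given weight $w_i=2$ for $\mu_i=q$, and weight $w_i=1$ otherwise, then
\begin{equation}\label{triangular}
F(z_i)=\mu_iz_i+(\text{terms of weight}>w_i\text{ with coefficients in }\cO).
\end{equation}
\end{proposition}

\begin{proof}
Identify $T=\Pi^{\rm ab}\otimes\cO$ with the $\cO$-span of the $x_i$. The linear part of $F$ acts by $q$ on the span of the $x_i$ with $i>2g$, and the quotient is $T_\ell J\otimes\cO$. Thus $\prod_j(F-\lambda_j)$ vanishes on $T$, and this span is the whole kernel of $F-q$. By Lagrange interpolation, $\Delta T\subset\bigoplus_j\ker(F-\lambda_j)$.

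Choose a basis $y_1,\dots,y_m$ of this direct sum consisting of eigenvectors, with $y_i=x_i$ for $i>2g$. Let $\mu_i$ be the eigenvalue of $y_i$, and put $z_i=\Delta^{-2}y_i$. Then $x_i\in\Delta\sum_j\cO z_j$. The difference $F(y_i)-\mu_iy_i$ is an integral series of order at least two in the $x_j$. As a series in the $z_j$ it is therefore divisible by $\Delta^2$. This proves integrality, and it proves \eqref{triangular} when $w_i=1$. For $i>2g$, equation \eqref{inertia} gives $F(y_i)=b_i((1+y_i)^q-1)b_i^{-1}$. Every term other than $qy_i$ contains $z_i$ and at least one more letter, so its weight is at least three.
\end{proof}

\section{Small denominators}

\subsection{The Bruno integral}
In this subsection $\lambda_1,\dots,\lambda_r\in\Zl^{\,*}$ are arbitrary algebraic numbers. We assume that they lie in a number field of degree at most $d$, and that their absolute logarithmic heights are at most $\log Q$, where $Q\geq2$. Put $L=\log Q/\log\ell$. For $I=(i_1,\dots,i_r)\in\Z^r$, write $\lambda^I=\prod\lambda_k^{i_k}$ and $\|I\|=\sum|i_k|$.

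We use two estimates, both valid when $\lambda^I\neq1$. The first is Liouville's inequality
\begin{equation}\label{liouville}
v(\lambda^I-1)\leq 2dL\,\|I\|.
\end{equation}
It holds because the height of $\lambda^I-1$ is at most $2\|I\|\log Q$ and at least $d^{-1}v(\lambda^I-1)\log\ell$. The second is Yu's theorem \cite[p.~190]{Yu} (see also \cite[Proposition 3.10]{BEG}): for an effective constant $c_0=c_0(r,d)$,
\begin{equation}\label{yu}
v(\lambda^I-1)\leq c_0\,\ell^{d}(\log Q)^r\log(3\|I\|).
\end{equation}

For real $t>0$, define
$$
s(t)=\min\{\|I\|;\ \lambda^I\neq1,\ v(\lambda^I-1)\geq t\},
\qquad
B(\lambda)=\int_0^\infty\frac{dt}{s(t)},
$$
where the minimum of the empty set is $\infty$.

\begin{theorem}\label{bruno}
There is an effective constant $c=c(r,d)$ such that, for every prime $\ell$,
$$
B(\lambda)\leq c\,\frac{\log Q}{\log\ell}.
$$
\end{theorem}

\begin{proof}
The constants $c_1,c_2$ below depend only on $r$ and $d$. By \eqref{yu}, we have $s(t)\geq e^{t/Y}/3$ with $Y=(Q\ell)^{c_1}$. Put
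$$
H=12Y^2\ell^2,\qquad W=\frac{\log(r!\,H^r)}{\log\ell},
$$
so that $1\leq W\leq c_2(1+L)$. Let $t_1<\dots<t_n$ be the positive values of $v(\lambda^I-1)$ for $\|I\|\leq H$ and $\lambda^I\neq1$. Put $t_0=0$.

For $t>t_n$ we have $s(t)>H$, and hence $s(t)\geq(H/3)^{1/2}e^{t/2Y}$. Therefore
\begin{equation}\label{tail}
\int_{t_n}^\infty\frac{dt}{s(t)}\leq 2Y\sqrt{3/H}=\frac1\ell\leq2L.
\end{equation}
On $(t_{k-1},t_k]$ the function $s$ is constant, and by \eqref{liouville} it is at least $\max(1,t_k/2dL)$. So the contribution $B_k$ of this interval satisfies
\begin{equation}\label{Bk}
B_k\leq\min(2dL,\ t_k-t_{k-1}).
\end{equation}

We claim that there are no values $1<\tau_0<\dots<\tau_r$ among the $t_k$ with all gaps $\tau_{i+1}-\tau_i$ larger than $W$. Suppose there are, and write $\tau_i=v(\lambda^{I_i}-1)$ with $\|I_i\|\leq H$. By Cramer's rule, the $r+1$ vectors $I_i\in\Z^r$ satisfy a nontrivial relation $\sum a_iI_i=0$ with integers $|a_i|\leq r!\,H^r$. Let $i$ be the least index with $a_i\neq0$. Then $i<r$, since $I_r\neq0$. From $\lambda^{a_iI_i}=\prod_{k>i}\lambda^{-a_kI_k}$ we get $v(\lambda^{a_iI_i}-1)\geq\tau_{i+1}$. On the other hand, $\tau_i>1/(\ell-1)$, so
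$$
v(\lambda^{a_iI_i}-1)=\tau_i+v(a_i)\leq\tau_i+W.
$$
This contradiction proves the claim.

It follows that $t_1,\dots,t_n$ split into at most $r+1$ groups of consecutive terms, each of diameter at most $W$. Indeed, the terms in $(0,1]$ form one group, and the remaining terms can be grouped greedily from the left. Distinct $t_k$ differ by at least $1/d$, so a group has at most $dW$ terms besides its first one. By \eqref{Bk}, the sum of the $B_k$ over one group is at most
$$
2dL+\min(W,\ 2d^2WL).
$$
If $L\geq1$, then $W\leq2c_2L$. If $L<1$, then $2d^2WL\leq4c_2d^2L$. Together with \eqref{tail}, this proves the theorem.
\end{proof}

\begin{remark}
Suppose that $r=1$, that $\ell>2$, and that $\lambda$ topologically generates $\Z_\ell^*$. Then $s(t)=(\ell-1)\ell^{\lceil t\rceil-1}$ and $B(\lambda)=\ell/(\ell-1)^2$. This is the slope of the denominator estimate for associators in \cite{APS}.
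\end{remark}

\subsection{Invariant traces}
We return to the notation of Section \ref{curves}. For a word $\alpha$ in the letters $z_1,\dots,z_m$, let $w(\alpha)$ be its weight. Let $[\alpha]\in\Z^r$ count its letters according to their eigenvalues. The algebraic number $\lambda^{[\alpha]}$ has complex absolute value $q^{w(\alpha)/2}$.

\begin{proposition}\label{traces}
Let $Z=(Z_1,\dots,Z_m)$ be square matrices over $\cO$ with $v(Z_i)\geq\epsilon>8B(\lambda)$. Assume that $\tr F(\alpha)(Z)=\tr\alpha(Z)$ for all words $\alpha$. Then $\tr\alpha(Z)=0$ for all nonempty words $\alpha$.
\end{proposition}

\begin{proof}
By \eqref{triangular}, we have $F(\alpha)=\lambda^{[\alpha]}\alpha+\sum_\beta a_{\alpha\beta}\beta$ with $a_{\alpha\beta}\in\cO$. Here $\beta$ is obtained from $\alpha$ by replacing one or more letters by words of larger weight. A replacement which raises the weight by $\delta\geq1$ removes one letter and inserts at most $2+\delta$ letters. Since $3+\delta\leq4\delta$, we obtain
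\begin{equation}\label{step}
w(\beta)>w(\alpha),\qquad\|[\beta]-[\alpha]\|\leq4\big(w(\beta)-w(\alpha)\big).
\end{equation}
Put $\phi(\alpha)=\tr\alpha(Z)$. Then $v(\phi(\alpha))\geq\epsilon\,w(\alpha)/2$, and invariance gives the recursion
$$
(1-\lambda^{[\alpha]})\,\phi(\alpha)=\sum_\beta a_{\alpha\beta}\,\phi(\beta).
$$

Suppose that $\phi(\alpha_0)\neq0$ for a nonempty word $\alpha_0$. By repeatedly choosing a term of least valuation on the right, we get words $\alpha_0,\alpha_1,\dots$ such that consecutive words satisfy \eqref{step} and
$$
v(\phi(\alpha_{k+1}))\leq v(\phi(\alpha_k))+\theta_k,\qquad\theta_k=v(\lambda^{[\alpha_k]}-1)<\infty.
$$

Fix $t>0$. If $\theta_k\geq t$, then $w(\alpha_k)\geq s(t)$. If also $\theta_{k'}\geq t$ for some $k'>k$, put $I=[\alpha_{k'}]-[\alpha_k]$. Then $v(\lambda^I-1)\geq t$, and $\lambda^I\neq1$ because the two weights differ. By \eqref{step}, it follows that $w(\alpha_{k'})-w(\alpha_k)\geq s(t)/4$. Hence at most $4w(\alpha_K)/s(t)$ indices $k<K$ have $\theta_k\geq t$. Integrating over $t$, we find $\sum_{k<K}\theta_k\leq4B(\lambda)\,w(\alpha_K)$. Thus
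$$
\frac\epsilon2\,w(\alpha_K)\leq v(\phi(\alpha_K))\leq v(\phi(\alpha_0))+4B(\lambda)\,w(\alpha_K).
$$
As $K\to\infty$, this contradicts $\epsilon>8B(\lambda)$.
\end{proof}

\section{Congruences with the trivial representation}

\subsection{The uniform bound}
We can now prove the main result.

\begin{theorem}\label{main}
For each $g\geq0$ there is an effective constant $c(g)>0$ with the following property. Let $X$ be a smooth geometrically connected curve of genus $g$ over $\F_q$ whose points at infinity are rational, and let $\ell\nmid q$ be a prime. Let $\rho:\pi_1(X_{\overline\F_q})\to\GL_n(\Zl)$ be semisimple, arithmetic, and trivial modulo $\ell^N$. If $\ell^N\geq q^{c(g)}$, then $\rho$ is trivial.

For affine $X$, the same holds with ``periodic'' in place of ``arithmetic''.
\end{theorem}

\begin{proof}
If $X$ is projective, it has a point over $\F_{q^{2g+1}}$ by the Weil bound. We extend the field and remove this point, which multiplies the constant by $2g+1$. So assume that $X$ is affine and $\rho\circ F^M\cong\rho$.

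The representation $\tilde\rho=\bigoplus_{i=0}^{M-1}\rho\circ F^i$ is semisimple and trivial modulo $\ell^N$, and its trace is invariant under $F$. Extend it to $\cO[[\Pi]]\otimes\Q$ and put $Z_i=\tilde\rho(z_i)$, with $z_i$ as in Proposition \ref{coordinates}. Then $v(Z_i)\geq\epsilon=N-2v(\Delta)$. By \eqref{Delta} and Theorem \ref{bruno} with $Q=q$, we can choose $c(g)$ so that $\ell^N\geq q^{c(g)}$ implies $\epsilon>8B(\lambda)$.

The change of variables from $x$ to $z$ is linear, so $\tilde\rho(F(\alpha))=F(\alpha)(Z)$ for every word $\alpha$. Thus Proposition \ref{traces} applies. It shows that $\tr\tilde\rho$ vanishes on all nonempty words in the $z_i$, and hence on all nonempty words in the $x_i$. Every $\gamma\in\Pi$ is a series in the $x_i$ with constant term $1$. Therefore $\tr\tilde\rho(\gamma)=nM$ for all $\gamma$. Since $\tilde\rho$ is semisimple, it is trivial, and so is $\rho$.
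\end{proof}

\begin{theorem}\label{varieties}
Let $X$ be a normal connected variety over an algebraically closed field $\Omega$. There is a constant $C(X)>1$ such that, for every prime $\ell$ invertible in $\Omega$ and every real $N$ with $\ell^N\geq C(X)$, each semisimple arithmetic representation $\pi_1(X)\to\GL_n(\Zl)$ which is trivial modulo $\ell^N$ is trivial.
\end{theorem}

\begin{proof}
We may assume $\dim X\geq1$. Let $U\subset X$ be a smooth dense affine open subset. Then $\pi_1(U)\to\pi_1(X)$ is surjective. Cut $U$ by a generic linear subspace of codimension $\dim X-1$, defined over an algebraically closed extension of $\Omega$. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, the section is a smooth curve, and its preimage in each connected finite \'etale cover of $U$ is connected. So its fundamental group surjects onto $\pi_1(X)$. Since pull-backs of arithmetic representations are arithmetic, we may assume that $X$ is a smooth affine curve, of genus $g$.

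Fix a model of its smooth compactification over a finitely generated field $k$ over which the points at infinity are rational. Spread it out to a smooth proper curve with disjoint sections over a normal scheme $S$ of finite type over $\Z$ with function field $k$. Choose a closed point of $S$, with residue field $\F_q$, and let $\ell\nmid q$. By Grothendieck's specialization theorem \cite[XIII]{SGA1}, the pro-$\ell$ fundamental groups of $X$, of $X_{\bar k}$ and of the geometric special fibre are identified. Under this identification, the outer automorphism $F$ is induced by an element $\sigma\in\Gal(k^{\rm sep}/k)$ of a decomposition group.

An arithmetic representation $\rho$ is defined over a finitely generated extension $k'$ of $k$. The image of the absolute Galois group of $k'$ in that of $k$ is open, so it contains a positive power of $\sigma$. Hence, if $\rho$ is trivial modulo $\ell^N$, it is a periodic representation for the special fibre, and Theorem \ref{main} applies. In positive characteristic, take $C(X)=q^{c(g)}$. In characteristic zero, use two closed points with different residue characteristics and take the larger constant.
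\end{proof}

\subsection{The line with four punctures}
We now show that the bound in Theorem \ref{main} has to grow with $q$, already in genus zero.

\begin{theorem}\label{example}
Let $\ell\geq5$ be a prime dividing $q-1$. There is an $a\in\F_q\setminus\{0,1\}$ such that the geometric fundamental group of $X=\mathbb P^1\setminus\{0,1,a,\infty\}$ has an irreducible arithmetic representation of rank two which is trivial modulo $\ell^{v(q-1)}$.
\end{theorem}

\begin{proof}
Each of $a$, $1-a$ and $(a-1)/a$ is an $\ell$-th power for at most $(q-1)/\ell$ values of $a\in\F_q\setminus\{0,1\}$. Since $3(q-1)/\ell<q-2$, we can choose $a$ so that none of them is. Put $(a_1,a_2,a_3)=(0,1,a)$. Below, $(i,j,k)$ runs through the cyclic permutations of $(1,2,3)$. None of the ratios $(a_j-a_k)/(a_i-a_k)$ is an $\ell$-th power.

The group $\Pi$ is free on generators $\gamma_1,\gamma_2,\gamma_3$ of inertia groups at $a_1,a_2,a_3$. Let $e_k:\Pi\to\Z_\ell$ be the homomorphism sending $\gamma_k$ to $1$ and the other generators to $0$. In the quotient $\Pi\rtimes\hat\Z$ of $\pi_1(X)$, let $F_i$ be a Frobenius lift in the decomposition group containing $\gamma_i$. Take $F=F_1$. Then \eqref{inertia} holds with $b_i=FF_i^{-1}$.

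Let $t$ be the coordinate on $\mathbb P^1$. The Kummer character of $(t-a_k)^{1/\ell}$ takes the value $(a_i-a_k)^{(q-1)/\ell}$ on $F_i$, and similarly on $F_j$. So it is nontrivial on $b_j^{-1}b_i=F_jF_i^{-1}$. Its restriction to $\Pi$ factors through $e_k \bmod \ell$. Hence
$$
\kappa_k=e_k(b_j^{-1}b_i)\in\Z_\ell^*.
$$
Choose square roots $\beta_k\in\cO$ of the $\kappa_k$, and put $h=q-1$.

For $\xi\in(\cO^*)^3$, the vectors $u_1=(1,0)$, $u_2=(0,\xi_3)$ and $u_3=(-\xi_1/\xi_3,-\xi_2)$ satisfy $\det(u_i,u_j)=\xi_k$. For a vector $u$, let $E_u$ be the nilpotent operator $y\mapsto\det(u,y)\,u$. Define $\rho_\xi:\Pi\to\SL_2(\cO)$ by
$$
\rho_\xi(\gamma_i)=1+hE_{u_i}.
$$
This representation is trivial modulo $h$. It is irreducible because $u_1$ and $u_2$ are independent. By \eqref{inertia},
$$
\rho_\xi(F(\gamma_i))=1+hE_{u_i'},\qquad u_i'=\sqrt q\,\rho_\xi(b_i)\,u_i,
$$
where $\sqrt q\in\Z_\ell$. Put $\xi_k'=\det(u_i',u_j')=q\det(\rho_\xi(b_j^{-1}b_i)u_i,u_j)$.

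We have $\rho_\xi(\gamma)\equiv1+h\sum_\nu e_\nu(\gamma)E_{u_\nu}\bmod h^2$. The determinant $\det(E_{u_\nu}u_i,u_j)$ equals $-\xi_i\xi_j$ for $\nu=k$, and it vanishes for $\nu=i,j$. Therefore
$$
\frac{\xi_k'-\xi_k}{h}=\xi_k-\kappa_k\xi_i\xi_j+hR_k(\xi),
$$
where $R_k$ lies in the $\ell$-adic completion of $\cO[\xi_1,\xi_2,\xi_3^{\pm1}]$. The system $\xi_k-\kappa_k\xi_i\xi_j=0$ has the solution $\xi_k=(\beta_i\beta_j)^{-1}$, and its Jacobian determinant there is
$$
\det\begin{pmatrix}1&-1&-1\\-1&1&-1\\-1&-1&1\end{pmatrix}=-4.
$$
By Hensel's lemma, there is a $\xi\in(\cO^*)^3$ with $\xi'=\xi$.

For this $\xi$, let $A\in\SL_2(\cO)$ send $u_1,u_2$ to $u_1',u_2'$. It sends $u_3$ to $u_3'$, since a vector is determined by its determinants with the vectors of a basis. Hence $\rho_\xi\circ F=A\rho_\xi A^{-1}$. The group $\SL_2(\cO)$ is profinite, so $F\mapsto A$ extends $\rho_\xi$ to a continuous representation of $\Pi\rtimes\hat\Z$. Thus $\rho_\xi$ is arithmetic.
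\end{proof}

\begin{remark}
By Linnik's theorem, for every integer $N\geq1$ there is a prime $q\equiv1\bmod\ell^N$ with $q\leq\ell^{cN}$, where $c$ is an absolute constant. So $q^{c(0)}$ cannot be replaced by $q^{o(1)}$ in Theorem \ref{main}.
\end{remark}

\begin{remark}
Litt asked in \cite[Question 4.3.5]{L1} whether, for a curve over a finite field, Frobenius eigenvectors span a dense subspace of the convergent group algebra of some radius $\ell^{-r}$, with $r$ depending only on $\ell$ and the gonality. Such density implies that semisimple arithmetic representations which are trivial modulo $\ell^N$, $N>r$, are trivial (see \cite[\S1.3]{KL}). The curves in Theorem \ref{example} have gonality one, and $v(q-1)$ is unbounded as $q$ runs through the powers of any prime $p\neq\ell$. So the answer is negative in every characteristic $p>0$, for all $\ell\geq5$ different from $p$.
\end{remark}

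\section{Families of varieties}

\subsection{Level structures}
An abelian scheme $A$ has a full level $M$ structure if $A[M]$ is a constant group scheme.

\begin{theorem}\label{level}
Let $X$ be a normal connected variety over an algebraically closed field $\Omega$. There is a number $M_0(X)$ with the following property. If an abelian scheme over $X$, of any dimension, has a full level $M$ structure, where $M>M_0(X)$ is invertible in $\Omega$, then its generic fibre is isogenous to an abelian variety defined over $\Omega$.
\end{theorem}

\begin{proof}
Take $M_0=\lceil C(X)\rceil!$, with $C(X)$ as in Theorem \ref{varieties}. Then $M$ is divisible by a prime power $\ell^N\geq C(X)$. The monodromy representation on the $\ell$-adic Tate module is arithmetic and trivial modulo $\ell^N$. It is semisimple by \cite[3.4.13]{De}, hence trivial.

We conclude as in \cite{KL}. All $\ell$-power torsion points of the generic fibre $A$ are rational over $K=\Omega(X)$. By the Lang--N\'eron theorem \cite{Co}, the quotient of $A(K)$ by the $\Omega$-points of the $K/\Omega$-trace of $A$ is finitely generated. The divisible group $A[\ell^\infty](K)$ maps to zero in this quotient, and it is Zariski dense in $A$. So the trace map is surjective. Its kernel is finite, so it is an isogeny.
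\end{proof}

\subsection{Congruences with a geometric local system}
Let $k$ be a finite field or a finitely generated field of characteristic zero. Let $X$ be a smooth geometrically connected curve over $k$, and let $f:Y\to X$ be smooth and projective. Fix $i\geq0$, and put $V=R^if_*\Ql$ and $\Gamma=\pi_1(X_{\bar k})$.

\begin{theorem}\label{FM}
There is a constant $C=C(f,i)>1$ such that the following holds for all sufficiently large $\ell$. Let $\rho:\Gamma\to\GL_n(\Zl)$ have irreducible reduction over $\overline\F_\ell$, and assume that $\rho\otimes\Ql$ is a direct summand of $V|_\Gamma$. Let $\rho'$ be a semisimple arithmetic representation of rank $n$ such that $\tr\rho'\equiv\tr\rho\bmod\ell^N$, where $\ell^N\geq C$. Then $\rho'\cong\rho$.
\end{theorem}

\begin{proof}
We may assume that $X$ is affine. Suppose first that $k=\F_q$. The sheaf $\End V$ is self-dual and pure of weight zero, and its $L$-function is independent of $\ell$. By \cite{De}, its $H^1_c$ has integer weights at most $1$, and its $H^2_c$ has weight $2$. Also $H^0_c=0$. So no cancellation occurs in the $L$-function. By Poincar\'e duality, the characteristic polynomial of geometric Frobenius on $H^1(\Gamma,\End V)$ has rational coefficients and is independent of $\ell$, and its roots have positive integer weights.

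In characteristic zero, spread out $f$ and the compactification of $X$ over a smooth $\Z$-scheme, and fix a closed point with residue field $\F_q$. The sheaves $\End V$ are tame along the boundary by Abhyankar's lemma. So their cohomology commutes with specialization for all $\ell\nmid q$ \cite[XIII]{SGA1}, and the same conclusion holds for a Frobenius element at this point.

In both cases, lift the Frobenius element to $\pi_1(X)$, and let $\tau$ be its $b!$-th power, where $b$ is the rank of $V$. The representation $V|_\Gamma$ is semisimple \cite[3.4.13]{De}, and $\tau$ preserves each of its isotypic components. Write the component of $\rho$ as $\rho\otimes P$. Then $\End\rho\otimes{\rm id}_P$ is a direct summand of $\End V$ for the action of $\Gamma$ and $\tau$. Hence $H^1(\Gamma,\End\rho\otimes\Ql)$ has bounded dimension. After replacing $\tau$ by its inverse if necessary, its eigenvalues on this space lie in a fixed finite set of Weil numbers of positive weight.

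As in \cite{L2}, consider the universal deformation ring $R$ of the reduction $\bar\rho$ \cite{Ma}. Since $X$ is affine, $H^2(\Gamma,\End\bar\rho)=0$. So $R\cong\cO[[x_1,\dots,x_m]]$, and we may assume that $\rho$ is the origin. The ring $R$ is topologically generated by traces \cite{Ca}. The element $\tau$ acts on $R$ and fixes the origin. The tangent space of the generic fibre at the origin is the cohomology group above.

For $\ell>b$, the congruence of traces shows that the reduction of $\rho'$ has the same characteristic polynomials as $\bar\rho$. It is therefore isomorphic to $\bar\rho$, and $\rho'$ defines a point $\xi$ of $R$. Since $R$ is generated by traces, $v(\xi)\geq N$. Since $\rho'$ is arithmetic, $\xi$ is periodic under $\tau$. By Proposition \ref{periodic} below, $\xi=0$ if $C$ and $\ell$ are large enough.
\end{proof}

\appendix

\section{Periodic points of $\ell$-adic power series}

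Here the variables commute, and the linear part of the map need not be semisimple. Only Liouville's inequality is used.

Let $q>1$, and let $\Sigma$ be a finite set of algebraic numbers. Assume that each $\lambda\in\Sigma$ has absolute value $q^{w(\lambda)/2}$ in all complex embeddings, where $w(\lambda)$ is a positive integer.

\begin{proposition}\label{periodic}
Given $\Sigma$ and $m$, there is a constant $c$ such that the following holds for all sufficiently large $\ell$ and all embeddings $\Q(\Sigma)\subset\Ql$. Let $F$ be an $\cO$-algebra automorphism of $\cO[[x_1,\dots,x_m]]$ which fixes the origin and whose linear part has eigenvalues in $\Sigma$. Then every periodic point $\xi\neq0$ of $F$ in the open unit polydisc satisfies $v(\xi)\leq c/\log\ell$.
\end{proposition}

\begin{proof}
Let $\bar w$ be the largest weight in $\Sigma$. For large $\ell$, the field $\Q(\Sigma)$ is unramified at $\ell$ and the elements of $\Sigma$ are units. Moreover, two products of elements of $\Sigma$, of weight at most $\bar w$, which are congruent modulo the maximal ideal are equal.

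The automorphisms fixing the origin form a profinite group with an open pro-$\ell$ subgroup. In the closure of the group generated by $F$, we can therefore write $F=\omega G$, where $\omega$ has finite order prime to $\ell$ and $G$ topologically generates a pro-$\ell$ group. After enlarging $\cO$, choose coordinates which are eigenvectors of $\omega$ and in which the linear part of $G$ is triangular:
$$
\omega(x_i)=\zeta_ix_i,\qquad G(x_i)=u_ix_i+\sum_Ia_{iI}x^I.
$$
In the sum we have $\zeta^I=\zeta_i$, and either $x^I=x_k$ with $k<i$, or $\|I\|\geq2$. The number $\mu_i=\zeta_iu_i$ lies in $\Sigma$, and $\zeta_i$ is its Teichm\"uller representative. So $j_i=v(u_i-1)$ is a positive integer. Give $x_i$ the weight $w_i=w(\mu_i)$, and write $w(I)$ for the weight of $x^I$.

Put $\epsilon=v(\xi)$ and $\eta=2/(\ell-1)$. We may assume $\epsilon\geq2m\eta$, since otherwise the bound holds. We first show that $G(\xi)=\xi$. If $F^M$ fixes $\xi$, then so does $G^M$, by continuity. Rescale $x_i$ by a scalar of valuation $(2m+1-i)\eta$. In the new coordinates, $\xi$ lies in the closed unit polydisc, and $G$ is an analytic self-map of this polydisc which is congruent to the identity modulo $\ell^\eta$. Since $\eta>1/(\ell-1)$, Poonen's theorem \cite[Theorem 1]{Po} shows that $n\mapsto G^n(\xi)$ is given by power series in $n$ which converge on the closed unit disc. They take the value $\xi$ at infinitely many integers, so they are constant.

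Next we show that, whenever $\xi_i\neq0$, there is a monomial $x^{J(i)}$ with
\begin{equation}\label{J}
\zeta^{J(i)}=\zeta_i,\qquad w(J(i))>w_i,\qquad v(\xi^{J(i)})\leq v(\xi_i)+\nu_i\,j_i.
\end{equation}
Here $\nu_i\leq m$ is the position of $(w_i,i)$ in the lexicographic order, and we use induction on $\nu_i$. The equation $(1-u_i)\xi_i=\sum a_{iI}\xi^I$ provides an $I$ in the sum with $v(\xi^I)\leq v(\xi_i)+j_i$. If $w(I)>w_i$, take $J(i)=I$. Otherwise the congruence $\mu^I\equiv\mu_i$ is an equality, so $w(I)=w_i$ and $u^I=u_i$. Then some variable $x_k$ occurring in $x^I$ has $j_k\leq j_i$. It also has $\xi_k\neq0$ and $\nu_k<\nu_i$. Replacing one factor $x_k$ of $x^I$ by $x^{J(k)}$ gives \eqref{J}.

Now start with a variable $x^{I_0}$ which does not vanish at $\xi$. Given $x^{I_n}$, choose a variable $x_k$ in it for which $j_k$ is least, and put $\theta_n=j_k$. Let $x^{I_{n+1}}$ be obtained by replacing one factor $x_k$ by $x^{J(k)}$. Then $\zeta^{I_n}$ does not depend on $n$, the weights $w(I_n)$ strictly increase, and
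$$
v(\xi^{I_{n+1}})\leq v(\xi^{I_n})+m\theta_n,\qquad
\|I_{n+1}-I_n\|\leq(\bar w+2)\big(w(I_{n+1})-w(I_n)\big).
$$

Suppose that $\theta_n=\theta_{n'}=j$ with $n<n'$. All variables $x_k$ in the two monomials have $j_k\geq j$. So $\mu^{I_{n'}-I_n}=u^{I_{n'}-I_n}\equiv1\bmod\ell^j$, and this number is not $1$ because the weights differ. By \eqref{liouville},
$$
j\leq\frac{c'}{\log\ell}\big(w(I_{n'})-w(I_n)\big),
$$
where $c'$ depends only on $\Sigma$. We sum over consecutive occurrences of $j$, and then over the at most $m$ possible values of $j$. This gives
$$
\sum_{n<K}\theta_n\leq\sum_{k=1}^mj_k+\frac{mc'}{\log\ell}\,w(I_K).
$$
Therefore
$$
\frac{\epsilon}{\bar w}\,w(I_K)\leq v(\xi^{I_K})\leq v(\xi^{I_0})+m\sum_{k=1}^mj_k+\frac{m^2c'}{\log\ell}\,w(I_K).
$$
Letting $K\to\infty$, we obtain $\epsilon\leq m^2\bar wc'/\log\ell$.
\end{proof}

\end{document}
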